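\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fol}{\textrm{\upshape F\o l}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

\begin{document}

\title{The Hilbert compression and F\o lner functions\\ of finitely presented amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that for every computable function $\phi$ increasing to
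infinity there is a finitely presented amenable group all of whose Lipschitz
maps into Hilbert space have compression $\mathrm{o}(\phi)$. In particular, a
finitely presented amenable group can have Hilbert compression exponent zero.
The hypothesis of computability cannot be dropped. Our groups also have
F\o lner functions exceeding any prescribed computable function, which answers
a question of Gromov, and they show that amenability is a $\Pi^0_2$-complete
property of finite presentations. The estimates come from making an embedding
equivariant on a finite subgroup and expanding it in Walsh characters, as
Austin, Naor and Valette~\cite{ANV} did for the lamplighter group. The finite
subgroups come from a locally finite ring whose relations simulate a Turing
machine.
\end{abstract}

\section{Introduction}

Let $G$ be an infinite group with a finite symmetric generating set $S$, word
length $|\cdot|$ and left-invariant word metric $d$. The \textbf{compression}
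of a Lipschitz map $f$ from $G$ into a Hilbert space $\calH$ is the function
\[\rho_f(r) := \inf\big\{\|f(x)-f(y)\|:\ d(x,y)\ge r\big\}.\]
The \textbf{Hilbert compression exponent} of $G$, introduced in~\cite{GK}, is
the supremum of those $\alpha\geq 0$ for which some such $f$ satisfies
$\rho_f(r)\gtrsim r^\alpha$ for large $r$. If $G$ is amenable then there is
always an $f$ with $\rho_f(r)\to\infty$~\cite{BCV}. It is assembled from almost
invariant finite subsets of $G$, whose size is measured by the
\textbf{F\o lner function}
\[\Fol_G(n) := \min\big\{|F|:\ \emptyset\neq F\subseteq G,\ \
|Fs\triangle F|\le |F|/n\ \hbox{ for all } s\in S\big\}.\]

Among finitely generated amenable groups both invariants can be as bad as one
likes. Arzhantseva, Dru\c{t}u and Sapir~\cite{ADS} constructed finitely
generated groups with exponent zero, and Austin~\cite{Aus} gave the first
amenable example. Amenable groups with arbitrarily poor compression were then
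found by Olshanskii and Osin~\cite{OO} and by Bartholdi and
Erschler~\cite{BE}; see also Brieussel and Zheng~\cite{BZ}.
Erschler~\cite{Ers06} showed that F\o lner functions can grow arbitrarily
fast. In these constructions a new piece of bad geometry is inserted at each of
infinitely many scales, using infinitely many relations.

We will study what can happen when the group is \emph{finitely presented}.
Gromov~\cite{Gro} asked whether a single recursive, or even primitive
recursive, function asymptotically bounds the F\o lner functions of all
finitely presented amenable groups. He also asked whether, at the other
extreme, the amenability of such a group can be unprovable in arithmetic.
Cavaleri~\cite{Cav} proved that each individual group admits a computable
bound, and that there is a common computable bound along any recursively
enumerable family of presentations of amenable groups. To our knowledge
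Gromov's questions have remained open, and no finitely presented amenable group
was known to have exponent zero. Our main results show that computability is
the only restriction:

\begin{thm}\label{thm:main}
Let $\phi:\bbN\to\bbN$ be computable, non-decreasing and unbounded. There is a
finitely presented amenable group $G$ such that every Lipschitz map
$f:G\to\calH$ satisfies
\[\rho_f(r)=\mathrm{o}\big(\phi(r)\big)\qquad\hbox{as } r\to\infty.\]
\end{thm}

\begin{thm}\label{thm:folner}
Let $\Psi:\bbN\to\bbN$ be computable. There is a finitely presented amenable
group $G$ such that $\Fol_G(n)\ge\Psi(n)$ for all sufficiently large $n$.
\end{thm}

In both theorems $G$ is an extension of a locally finite group by $\bbZ^2$, and
so is elementary amenable. Taking $\phi(r)=\lfloor\log r\rfloor$ gives exponent
zero, and Theorem~\ref{thm:folner} answers the first of Gromov's questions in
the negative.

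We will obtain the estimates by the representation-theoretic method
of~\cite{ANV}. By an averaging argument of Aharoni, Maurey and
Mityagin~\cite{AMM} and of Gromov (see~\cite{CTV}), a Euclidean embedding of a
finite group may be replaced by an \textbf{equivariant} one, that is, by the
orbit map of a unitary representation. One can then decompose the
representation into Walsh characters of a normal subgroup of `lamp
configurations', and compare the displacement along that subgroup with the
displacement by the generators. For the lamplighter group this comparison gives
no obstruction, and in~\cite{ANV} it led instead to an optimal embedding. We
apply it to finite groups in which it gives a very strong obstruction, by an
argument due to Burger~\cite{Bur} and Shalom~\cite{Sha}.

The new work lies in making finitely many relations force enormous finite
groups of this kind to be generated by short words, while keeping the whole
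group amenable. Our group is the Steinberg group of a suitable ring, extended
by a Houghton group. Its finite presentability rests on ideas of Krsti\'c and
McCool~\cite{KM} and of de Cornulier~\cite{Cor}, and the ring uses a
simulation of machines in the manner of Post~\cite{Post}. In
Section~\ref{sec:coda} we show that Theorem~\ref{thm:main} is optimal, answer
the second of Gromov's questions, and list some open problems.

\medskip
\textbf{Remark on notation}\hspace{5pt} We write $\lesssim$ and $\gtrsim$ for
inequalities up to a positive factor which may depend on the group $G$ and its
generators, but on nothing else. Our convention for commutators is
$[x,y]=xyx^{-1}y^{-1}$, and rings are associative unital $\bbF_2$-algebras. A
group or ring is \textbf{locally finite} if each of its finite subsets generates
a finite subgroup or subring. \fin

\section{The groups}

We first reduce the problem to finding a ring with certain properties. We then
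construct the ring, and finally define the group and prove the two theorems.

\subsection{Steinberg groups and their representations}\label{subs:steinberg}

Fix a countably infinite set $X$, three of whose elements we call $1,2,3$. The
\textbf{Steinberg group} $\St(R)$ of a ring $R$ has generators $x_{ij}(r)$, for
distinct $i,j\in X$ and $r\in R$, and relations
\begin{align*}
x_{ij}(r)x_{ij}(r')&=x_{ij}(r+r'),\\
[x_{ij}(r),x_{jl}(r')]&=x_{il}(rr')&&\hbox{if } i\neq l,\\
[x_{ij}(r),x_{pq}(r')]&=1&&\hbox{if } j\ne p\hbox{ and } i\neq q.
\end{align*}
Sending $x_{ij}(r)$ to the elementary matrix $1+re_{ij}$ defines a
homomorphism, and the kernel of this homomorphism is central in
$\St(R)$~\cite[Theorem 5.1]{Mil}.

\begin{lem}\label{lem:locfin}
If $R$ is locally finite then so is $\St(R)$.
\end{lem}

\textbf{Proof}\hspace{5pt} Any finite subset lies in the subgroup $L$ generated
by the $x_{ij}(r)$ with $r$ in a finite subring and $i,j$ in a finite set of at
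least three indices. The matrix image of $L$ is finite, so the centre of $L$
has finite index, and $[L,L]$ is finite by Schur's theorem. The second relation
shows that $L=[L,L]$. \qed

\medskip
Suppose that $u\in R$ generates a finite subring $A=\bbF_2[u]$. Put
\[v(y,z):=x_{13}(y)x_{23}(z),\qquad V_u:=\{v(y,z):\ y,z\in A\}.\]
Passing to matrices shows that $V_u$ is a copy of the additive group $A^2$. It
is a discrete cube, and it will be our group of lamp configurations. It is
normalized by the six elements of
\[T_u:=\big\{x_{12}(1),\ x_{21}(1),\ x_{12}(u),\ x_{21}(u),\ x_{13}(1),\
x_{23}(1)\big\},\]
since for $c\in A$ conjugation by $x_{12}(c)$ sends $v(y,z)$ to $v(y+cz,z)$,
and conjugation by $x_{21}(c)$ sends it to $v(y,z+cy)$.

The next lemma is the Burger--Shalom argument~\cite{Bur,Sha} (see
also~\cite{Kas}) in the form that we need.

\begin{lem}\label{lem:walsh}
Let $\pi$ be a unitary representation of a subgroup of $\St(R)$ containing
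$T_u$ and $V_u$, and let $P$ be the orthogonal projection onto the
$V_u$-invariant vectors. If $\|\pi(s)\xi-\xi\|\le\eps$ for all $s\in T_u$, then
$\|\xi-P\xi\|\le 11\eps$.
\end{lem}

\textbf{Proof}\hspace{5pt} As $P$ commutes with $\pi(T_u)$, we may replace
$\xi$ by $\xi-P\xi$ and assume that $P\xi=0$. The characters of $V_u$ are the
\textbf{Walsh functions}
\[W_{\lambda,\mu}\big(v(y,z)\big):=(-1)^{\lambda(y)+\mu(z)},\]
indexed by pairs of linear functionals $\lambda,\mu:A\to\bbF_2$. For a set $E$
of pairs let $w(E)$ be the squared norm of the projection of $\xi$ onto the sum
of the corresponding isotypic subspaces. The elements of $T_u$ permute these
subspaces. Writing $(\lambda c)(z):=\lambda(cz)$, the element $x_{12}(c)$ acts
by $(\lambda,\mu)\mapsto(\lambda,\mu+\lambda c)$, and $x_{21}(c)$ acts by
$(\lambda,\mu)\mapsto(\lambda+\mu c,\mu)$. For $s\in T_u$ we have
$|w(sE)^{1/2}-w(E)^{1/2}|\le\eps$, and hence
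\begin{equation}\label{eq:mass}
|w(sE)-w(E)|\le 2\eps\|\xi\|.
\end{equation}

Let $\nu(\lambda)$ be the least $m\ge0$ with $\lambda(u^m)\ne0$, and set
$\nu(0):=\infty$. Divide the non-zero pairs into three sets $E_<$, $E_=$ and
$E_>$ according to how $\nu(\lambda)$ compares with $\nu(\mu)$. Let $Z$ be the
set of pairs with $\nu(\lambda)=0$ or $\nu(\mu)=0$. The hypothesis for
$x_{13}(1)$ and $x_{23}(1)$ gives $w(Z)\le\eps^2/2$.

If $1\le\nu(\lambda)<\infty$ then $\nu(\lambda u)=\nu(\lambda)-1$. Therefore
$x_{12}(u)$ maps $(E_<\cup E_=)\setminus Z$ into $E_>$, and symmetrically
$x_{21}(u)$ maps $(E_>\cup E_=)\setminus Z$ into $E_<$. With
$\delta:=2\eps\|\xi\|+\eps^2/2$, inequality~\eqref{eq:mass} yields
\[w(E_<)+w(E_=)\le w(E_>)+\delta\qquad\hbox{and}\qquad
w(E_>)+w(E_=)\le w(E_<)+\delta,\]
so that $w(E_=)\le\delta$. Next, $x_{12}(1)$ maps $E_<$ into $E_=$ and
$x_{21}(1)$ maps $E_>$ into $E_=$, so $w(E_<)$ and $w(E_>)$ are at most
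$2\delta$. Altogether $\|\xi\|^2\le 5\delta=10\eps\|\xi\|+\frac52\eps^2$, which
implies $\|\xi\|\le11\eps$. \qed

\medskip
We will also need an economical presentation of $\St(R)$. Krsti\'c and
McCool~\cite{KM} proved that Steinberg groups of finite rank at least four over
finitely presented rings are finitely presented. Here is a version of their
argument that respects the symmetries of an infinite generating set. We write
$\bbF_2\langle\calS\rangle$ for the free ring on a set $\calS$.

\begin{lem}\label{lem:pres}
The group $\St(\bbF_2\langle\calS\rangle)$ is presented by the generators
$x_{ij}(s)$, $s\in\calS\cup\{1\}$, and the following relations, in which
$s,s'\in\calS\cup\{1\}$:
\begin{align*}
x_{ij}(s)^2&=1,\\
[x_{ij}(s),x_{jl}(1)]=[x_{ij}(1),x_{jl}(s)]&=x_{il}(s)&&\hbox{if } i\ne l,\\
[x_{ij}(s),x_{pq}(s')]&=1&&\hbox{if } j\ne p\hbox{ and } i\ne q.
\end{align*}
If $R$ is the quotient of $\bbF_2\langle\calS\rangle$ by the ideal generated by
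a set $Q$, then $\St(R)$ is obtained by adding the relations $x_{ij}(r)=1$ for
$r\in Q$ and all $i\neq j$.
\end{lem}

\textbf{Proof}\hspace{5pt} We work in the group given by the displayed
presentation. By induction on $n$ we define elements $x_{ij}(w)$, for words $w$
in $\calS$ of length at most $n$, so that
\begin{itemize}
\item[(i)] $x_{ij}(w)$ commutes with $x_{pq}(w')$ whenever $j\ne p$, $i\ne q$
and $w,w'$ each have length at most $n$;
\item[(ii)] $[x_{ij}(w),x_{jl}(w')]=x_{il}(ww')$ whenever $i\ne l$ and $ww'$ has
length at most $n$;
\item[(iii)] $x_{ij}(w)^2=1$.
\end{itemize}
For $n=1$ these are the given relations.

The step uses one identity. Let $i,j,p,l$ be distinct, and put
$a=x_{ij}(w_1)$, $b=x_{jp}(w_2)$ and $c=x_{pl}(w_3)$. Suppose we know that
$[a,b]=x_{ip}(w_1w_2)$ and $[b,c]=x_{jl}(w_2w_3)$, and that (i) holds for these
five elements. Then $a$ commutes with $c$, and $[b,c]$ commutes with both
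$[a,b]$ and $c$. Hence
\[a[b,c]a^{-1}=\big[[a,b]b,c\big]=[b,c]\cdot\big[[a,b],c\big],\]
and $[b,c]$ commutes with the last factor. This gives
\begin{equation}\label{eq:assoc}
\big[x_{ij}(w_1),x_{jl}(w_2w_3)\big]=\big[x_{ip}(w_1w_2),x_{pl}(w_3)\big].
\end{equation}

Now let $w$ have length $n+1$. Consider the commutators
$[x_{ij}(w'),x_{jl}(w'')]$, where $j\notin\{i,l\}$ and $w=w'w''$ with both
factors non-empty. By~\eqref{eq:assoc}, in which $w_2$ may be empty, any two of
them with different middle indices $j$ are equal. Two with the same middle
index are both equal to a third. We define $x_{il}(w)$ to be their common
value.

To verify (i), write one of the two elements as such a commutator, with a
middle index outside $\{i,j,p,q\}$, and note that the other element commutes
with both of its entries. This first treats the case in which exactly one of
the words has length $n+1$, and then the case in which both do. The cases of
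(ii) with an empty word now follow from~\eqref{eq:assoc}, with $w_1$ or $w_3$
empty and the other two words non-empty. Finally $x_{il}(w)$ has the form
$[a,b]$ with $a^2=1$, and it commutes with $a$ by (i). So
$[a,b]^2=[a^2,b]=1$, which is (iii).

Extend $x_{ij}(\cdot)$ additively to $\bbF_2\langle\calS\rangle$. Properties
(i)--(iii) give all the Steinberg relations, and this proves the first
assertion. For the second, in any quotient of the Steinberg group the elements
$r$ such that $x_{ij}(r)=1$ for all $i\ne j$ form a two-sided ideal. \qed

\medskip
These lemmas tell us what to look for. We want a ring containing short products
$u$ for which $\bbF_2[u]$ is enormous, and yet the ring must be locally finite.
A finitely generated ring cannot do both at all scales. We therefore label the
generators by elements of $X$, and ask only that the generators and relations
be finite in number \emph{up to permutations of $X$}. Each relation then
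involves a bounded number of labels, but a deduction from the relations may use
labels that do not occur in its conclusion. We will use such spare labels to
provide clean workspace for a computation.

\subsection{The ring}\label{subs:ring}

Let $\Phi$ be a partial computable function from positive integers to positive
integers. Choose a deterministic Turing machine $\calM$ with one tape, infinite
to the right, which initially holds an infinite sequence of bits. The head
starts on the first cell and moves one cell to the left or right at each step,
and there are no moves out of the accepting state. We require that:
\begin{itemize}
\item $\calM$ accepts if and only if its input begins with $10^{k-1}1$ for some
$k\geq1$ such that $\Phi(k)$ is defined;
\item in that case the number $\ell(k)$ of cells visited depends only on $k$,
and $\ell(k)>k\Phi(k)$.
\end{itemize}
Such a machine is obtained effectively from a program for $\Phi$. It reads the
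prefix, and from then on treats each newly visited cell as empty. It computes
$\Phi(k)$, walks $k\Phi(k)$ cells to the right and accepts.

We record the visited part of the tape using a finite alphabet $\Sigma$. It
contains a \textbf{blank} $\circ$. Every other element of $\Sigma$ consists of
a tape symbol, possibly a state of $\calM$ (indicating the head), and any
subset of the two flags \emph{first} and \emph{last}. For a bit $\epsilon$, let
$\iota_\epsilon\in\Sigma$ consist of the symbol $\epsilon$, the initial state
and both flags. An \textbf{$\epsilon$-step} is a transformation
$(\sigma,\theta)\to(\sigma',\theta')$ of the contents of two adjacent cells, of
one of the following kinds.
\begin{itemize}
\item \emph{Internal steps.} Neither $\sigma$ nor $\theta$ is blank, $\sigma$
is not flagged last, and $\theta$ is not flagged first. Exactly one of them
carries a state, and the next move of $\calM$ takes the head to the other. The
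pair $(\sigma',\theta')$ is the result of this move, with the flags unchanged.
\item \emph{Extension steps.} The entry $\sigma$ carries a state and is flagged
last, the next move of $\calM$ is to the right, and $\theta=\circ$. The entry
$\sigma'$ is the rewritten cell, with its state and its flag last removed. The
entry $\theta'$ consists of the symbol $\epsilon$, the new state and the flag
last.
\end{itemize}
Observe that $\sigma$ and $\sigma'$ are never blank.

We refer to elements of $X$ as \textbf{names} and to elements of $X^2$ as
\textbf{tracks}. For a track $\tau=(c,a)$ and a name $b$, let
$\epsilon_\tau(b)$ be $1$ if $b=a$ and $0$ otherwise. The coordinate $c$ serves
only to make infinitely many tracks available for each $a$.

The ring $R_\Phi$ is generated by \textbf{letters} $h_b$, for $b\in X$, and
\textbf{marks} $m^\tau_\sigma$, for $\tau\in X^2$ and $\sigma\in\Sigma$. Its
relations are
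\begin{align}
m^\tau_\sigma m^{\tau'}_\theta&=m^{\tau'}_\theta m^\tau_\sigma
&&\hbox{if }\tau\ne\tau',\tag{R1}\\
m^\tau_\sigma m^\tau_\circ&=m^\tau_\sigma,\qquad m^\tau_\circ h_b=h_b,
\tag{R2}\\
h_b\,m^\tau_\circ&=h_b\,m^\tau_{\iota_\epsilon}
&&\hbox{where }\epsilon=\epsilon_\tau(b),\tag{R3}\\
m^\tau_\sigma\,h_b\,m^\tau_\theta&=m^\tau_{\sigma'}\,h_b\,m^\tau_{\theta'}
&&\hbox{for each $\epsilon_\tau(b)$-step }
(\sigma,\theta)\to(\sigma',\theta'),\tag{R4}\\
m^\tau_\sigma m^\tau_\theta&=0&&\hbox{if }\theta\ne\circ,\tag{R5}\\
m^\tau_\sigma&=0&&\hbox{if $\sigma$ carries the accepting state}.\tag{R6}
\end{align}
Permutations of $X$ act on $R_\Phi$ by renaming. The relations are homogeneous
for the grading in which letters have degree one and marks have degree zero.

Consider a word whose letters are $h_{b_1},\ldots,h_{b_n}$, in this order. For
$1\le i<n$ we call the gap between the $i^{\mathrm{th}}$ letter and the next
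one \textbf{cell $i$}. On track $\tau$ this cell has the \textbf{input bit}
$\epsilon_\tau(b_i)$. Thus (R3) starts a copy of $\calM$ in a blank cell, (R4)
runs it, and (R6) annihilates the word if it accepts. The marks already in a
word may be meaningless, but they occupy only finitely many tracks.

\begin{lem}\label{lem:finite}
If $\Phi$ is total then $R_\Phi$ is locally finite.
\end{lem}

\textbf{Proof}\hspace{5pt} Let $J$ be a finite set of names. It suffices to
show that the words in the generators whose names all lie in $J$ take finitely
many values in $R_\Phi$. By (R1), (R2) and (R5), a product of such marks is
either zero or a product of at most one mark from each track in $J^2$. So it is
enough to show that a word $w$ in these generators vanishes if its number $n$
of letters satisfies
\[n>|J|+\max_{k\le|J|}\ell(k).\]

Two of the first $|J|+1$ letters of $w$ have the same name. Hence some name $a$
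has consecutive occurrences at positions $i<i+k\le|J|+1$. Choose $c\notin J$
and put $\tau=(c,a)$. No mark of track $\tau$ occurs in $w$, and on this track
the input bits starting from cell $i$ begin with $10^{k-1}1$.

Use (R2) to insert one copy of $m^\tau_\circ$ into every cell. By (R1), the
unique $\tau$-mark in a cell can be moved to either end of that cell whenever
we wish. We may therefore apply (R3) in cell $i$, and then apply (R4)
repeatedly to carry out the computation of $\calM$. This computation uses the
cells $i,\ldots,i+\ell(k)-1$, all of which exist, and it ends in the accepting
state. So $w=0$ by (R6). \qed

\begin{lem}\label{lem:nonzero}
Let $a_1,\ldots,a_k$ be distinct names, let $u=h_{a_1}\cdots h_{a_k}$ and let
$m\geq1$. If $\Phi(k)$ is undefined, or if $m\le\Phi(k)$, then $u^m\ne0$ in
$R_\Phi$.
\end{lem}

\textbf{Proof}\hspace{5pt} Each relation equates a word with another word or
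with zero. So $u^m$ vanishes only if (R1)--(R4), applied in either direction,
can transform it into a word containing the left-hand side of (R5) or (R6).

The \textbf{$\tau$-projection} of a word is obtained by deleting the marks of
all other tracks. Relation (R1) changes no projection. An application of
(R2)--(R4) on track $\tau$ acts by the same relation on the $\tau$-projection
and leaves the other projections alone. Moreover, a left-hand side of (R5) or
(R6) survives in the projection to its own track. We may therefore fix $\tau$
and consider words and relations on that track only.

The sequence of $n=km$ letters never changes. We claim that every word
obtained from $u^m$ has the following three properties.
\begin{itemize}
\item[(a)] Only blank marks precede the first letter, and no marks follow the
last. In each cell, all the marks after the first are blank.
\end{itemize}
Define the \textbf{content} of a cell to be the subscript of its first mark, or
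$\circ$ if it has no marks. A \textbf{block} is an interval of cells with
non-blank contents, exactly one of which carries a state, and whose only flags
are the flag first on its first cell and the flag last on its last cell. A
block describes a configuration of $\calM$, if we regard the tape as starting
at the first cell of the block and fill the cells to the right of the block
with their input bits. Call the block \textbf{harmless} if $\calM$, run from
this configuration, does not accept while staying within the cells up to $n-1$.
\begin{itemize}
\item[(b)] The cells with non-blank contents form a disjoint union of blocks.
\item[(c)] Every block is harmless.
\end{itemize}
These properties hold for $u^m$ itself, and they exclude the left-hand sides of
(R5) and (R6). It remains to check that the relations preserve them.

The relations (R2) preserve (a) and change no contents.

Relation (R3) replaces the first mark of a cell, and so preserves (a). Applied
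from right to left it deletes a block consisting of one cell. Applied from left
to right it creates such a block, describing an initial configuration of
$\calM$, and we must show that this block is harmless. The input bits form a
sequence of period $k$ with at most one $1$ in each period; extend it
periodically to an infinite sequence. If $\calM$ accepts a tail of this
sequence, then that tail begins with $10^{k-1}1$ for this same $k$. So
$\Phi(k)$ is defined, and $\calM$ visits $\ell(k)>k\Phi(k)\geq n$ cells, which
is more than are available.

In (R4) the mark to the left of $h_b$ is non-blank on both sides of the
relation. By (a) it is therefore the only mark in its cell, while the mark to
the right of $h_b$ is the first in its cell. Thus (R4) preserves (a), and it
applies a step, forwards or backwards, to the contents of two adjacent cells.
The conditions on the flags ensure that an internal step takes place inside one
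block. They also ensure that an extension step adjoins a blank cell to the
right-hand end of a block, or, applied backwards, removes the last cell of a
block with at least two cells. In either case the symbol in that cell is its
input bit. So (b) is preserved, and one of the two configurations described by
the old and new blocks is the successor of the other under $\calM$. Since
$\calM$ is deterministic and has no moves out of the accepting state, one of
these blocks is harmless if and only if the other is. \qed

\subsection{The group itself}\label{subs:group}

Identify $X$ with the union of three disjoint copies of $\bbN$. The
\textbf{Houghton group} $H$ consists of the permutations of $X$ that act on
each copy as a translation outside a finite set. Brown~\cite{Bro} proved that
$H$ is finitely presented. The finitely supported permutations form a locally
finite normal subgroup $H_0$, with $H/H_0\cong\bbZ^2$. In particular $H$ has
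finitely many orbits on $X^n$ for every $n$. The pointwise stabilizer of a
finite subset of $X$ is isomorphic to $H$, as one sees by renumbering the
remaining points of each copy of $\bbN$.

Let $H$ act on $\St(R_\Phi)$ by permuting both the indices and the names, so
that $\gamma\in H$ sends $x_{ij}(r)$ to $x_{\gamma i,\gamma j}(\gamma r)$. Our
group is
\[G=G_\Phi:=\St(R_\Phi)\rtimes H.\]

\textbf{Proof of Theorems \ref{thm:main} and \ref{thm:folner}}\hspace{5pt} We
first study $G_\Phi$ for a general $\Phi$, and choose $\Phi$ at the end. From
Step 2 onwards $\Phi$ is assumed to be total.

\medskip
\textbf{Step 1: finite presentation}\hspace{5pt} Apply Lemma~\ref{lem:pres}
with $\calS$ the set of letters and marks. Let $Y$ be the resulting set of
formal generators $x_{ij}(s)$. Each is specified by a tuple of at most four
elements of $X$ and one of finitely many types. So $Y$ has finitely many
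$H$-orbits, and the stabilizer of each $y\in Y$ is finitely generated.

The relations (R1)--(R6) involve words of length at most three. For such a word
$w$ and any third index $p$, the element $x_{ij}(w)$ is expressed by iterated
commutators of generators with indices in $\{i,j,p\}$. Allowing all choices of
$p$, we obtain a set of defining relators of $\St(R_\Phi)$ which is
$H$-invariant and has finitely many orbits.

We now argue as in~\cite{Cor}. Start with a finite presentation of $H$. Add one
generator $y$ for each orbit in $Y$, together with relations saying that $y$
commutes with a finite generating set of its stabilizer. This presents the
semidirect product of the free group on $Y$ with $H$. Adding one relator from
each of the finitely many orbits gives a finite presentation of $G$.

\medskip
\textbf{Step 2: amenability}\hspace{5pt} By Lemmas~\ref{lem:finite}
and~\ref{lem:locfin} the group $\St(R_\Phi)$ is locally finite. Hence so is
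$\St(R_\Phi)\rtimes H_0$, which is normal in $G$ with quotient $\bbZ^2$. Thus
$G$ is elementary amenable.

\medskip
\textbf{Step 3: large cubes and short generators}\hspace{5pt} Choose
$\gamma\in H$ that fixes the indices $1,2,3$ and has an infinite orbit
$(a_n)_{n\in\bbZ}$, where $a_n=\gamma^na_0$. For $k\ge1$ put
$u_k:=h_{a_1}\cdots h_{a_k}$, and abbreviate $V_k:=V_{u_k}$ and
$T_k:=T_{u_k}$.

By Lemma~\ref{lem:nonzero} the powers $u_k^m$ with $1\le m\le\Phi(k)$ are
non-zero. They have different degrees, so they are linearly independent, and
\begin{equation}\label{eq:size}
|V_k|\ge4^{\Phi(k)}.
\end{equation}

For distinct $i,j\in\{1,2,3\}$ and $1\le n\le k$, the element
$x_{ij}(h_{a_n})=\gamma^nx_{ij}(h_{a_0})\gamma^{-n}$ has word length
$\lesssim k$. Split $u_k$ into halves repeatedly, using
$x_{ij}(ww')=[x_{il}(w),x_{lj}(w')]$ with $\{i,j,l\}=\{1,2,3\}$. This writes
$x_{ij}(u_k)$ as a product of at most $4^{\lceil\log_2k\rceil}\le4k^2$ such
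elements. Therefore
\begin{equation}\label{eq:short}
|s|\lesssim k^3\qquad\hbox{for all } s\in T_k.
\end{equation}

\medskip
\textbf{Step 4: compression}\hspace{5pt} Let $f:G\to\calH$ be Lipschitz, and
rescale it to be $1$-Lipschitz. The subgroup $\Gamma$ generated by $T_k$ and
$V_k$ is finite, by Step 2. As in~\cite[Section 3.1]{ANV}, we make
$f|_\Gamma$ equivariant by averaging over $\Gamma$. Let $\pi$ be the action of
$\Gamma$ by right translation on $L_2(\Gamma;\calH)$, with the uniform
probability measure, and let $\xi:=f|_\Gamma$. For $g\in\Gamma$ we have
\[\|\pi(g)\xi-\xi\|^2=\bbE\big[\|f(xg)-f(x)\|^2\,\big|\,x\in\Gamma\big],\]
and so
\[\rho_f(|g|)\le\|\pi(g)\xi-\xi\|\le|g|.\]
By~\eqref{eq:short} and Lemma~\ref{lem:walsh}, every $g\in V_k$ therefore
satisfies
\[\rho_f(|g|)\le\|\pi(g)\xi-\xi\|\le2\|\xi-P\xi\|\lesssim k^3.\]
Balls in $G$ grow at most exponentially, so by~\eqref{eq:size} some $g\in V_k$
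has $|g|\ge c\Phi(k)$, where $c>0$ does not depend on $k$. We conclude that
\begin{equation}\label{eq:compression}
\rho_f\big(c\Phi(k)\big)\lesssim k^3\qquad\hbox{for all } k\ge1.
\end{equation}

\medskip
\textbf{Step 5: F\o lner sets}\hspace{5pt} Let $F\subseteq G$ be finite and
non-empty, with $|Fs\triangle F|\le|F|/n$ for all $s\in S$. Let $\pi$ be the
right regular representation of $G$, and let
$\xi:=|F|^{-1/2}\boldsymbol{1}_F$. For $s\in T_k$,
\[\|\pi(s)\xi-\xi\|^2=\frac{|Fs\triangle F|}{|F|}\le\frac{|s|}{n}\lesssim
\frac{k^3}{n}.\]
By Lemma~\ref{lem:walsh} there is a constant $C$, independent of $k$ and $n$,
such that $\|\xi-P\xi\|\le1/2$ whenever $n\ge Ck^3$. In that case
\[\frac34\le\|P\xi\|^2=\langle P\xi,\xi\rangle
=\frac1{|F|}\sum_{x\in F}\frac{|xV_k\cap F|}{|V_k|}\le\frac{|F|}{|V_k|}.\]
Together with~\eqref{eq:size} this gives
\begin{equation}\label{eq:folner}
\Fol_G(n)\ge2^{\Phi(k)}\qquad\hbox{whenever } n\ge Ck^3.
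\end{equation}

\medskip
\textbf{Completion of the proof}\hspace{5pt} For Theorem~\ref{thm:main}, take
the total computable function
\[\Phi(k):=k\cdot\min\{r\geq1:\ \phi(r)\ge(k+1)^4\}.\]
Given a large $r$, let $k=\lfloor\phi(r)^{1/4}\rfloor$, which is also large.
Then $\phi(r)<(k+1)^4$, so $r<\Phi(k)/k\le c\Phi(k)$.
By~\eqref{eq:compression},
\[\rho_f(r)\lesssim k^3\le\phi(r)^{3/4}=\mathrm{o}\big(\phi(r)\big).\]

For Theorem~\ref{thm:folner}, take $\Phi(k):=1+\max\{\Psi(n):\ n\le(k+1)^4\}$.
Given a large $n$, let $k=\lfloor n^{1/4}\rfloor$. Then $n\ge Ck^3$,
and~\eqref{eq:folner} gives $\Fol_G(n)\ge2^{\Phi(k)}\ge\Psi(n)$. \qed

\section{Discussion and further questions}\label{sec:coda}

Subsection~\ref{subs:computable} explains why computability appears in our
theorems, and deduces a result on the complexity of amenability.
Subsection~\ref{subs:questions} records some problems that we have not solved.

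\subsection{Computable bounds always exist}\label{subs:computable}

Theorem~\ref{thm:folner} is optimal by Cavaleri's theorem~\cite{Cav}. The
corresponding fact for Theorem~\ref{thm:main} follows by combining his search
for almost invariant functions with the embedding of Bekka, Cherix and
Valette~\cite{BCV}. We include the short proof, since we will use the search
again.

\begin{prop}\label{prop:converse}
Every infinite finitely presented amenable group $G$ admits a Lipschitz map
$f:G\to\calH$ such that $\rho_f\ge\phi$ for some computable, non-decreasing and
unbounded function $\phi$.
\end{prop}

\textbf{Proof}\hspace{5pt} Let $\mu$ be a finitely supported probability
measure with rational weights on the free group on the generators, and let
$\bar\mu$ be its image in $G$. By enumerating consequences of the relators and
merging the words found to be equal, we obtain a computable non-increasing
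sequence of upper bounds for $\max_{s\in S}\|s\bar\mu-\bar\mu\|_1$. This
sequence eventually reaches the true value.

Given $n\geq1$, run this procedure for all $\mu$ in parallel until one of the
upper bounds is at most $4^{-n}$. By Reiter's criterion, the search terminates
for every $n$ if and only if $G$ is amenable. Let $\mu_n$ be the measure found,
and choose a strictly increasing computable sequence $(r_n)$ such that $\mu_n$
is supported on words of length at most $r_n$.

The unit vectors $\xi_n:=\sqrt{\bar\mu_n}\in\ell_2(G)$ satisfy
$\|s\xi_n-\xi_n\|\le2^{-n}$ for $s\in S$. So
\[f(g):=\bigoplus_{n\ge1}(g\xi_n-\xi_n)\]
is $1$-Lipschitz. If $d(x,y)>2r_n$ then $x\xi_n$ and $y\xi_n$ have disjoint
supports. Hence $\rho_f(r)^2\ge|\{n:\ 2r_n<r\}|$, and we may take $\phi(r)$ to
be the integer part of the square root of the right-hand side. \qed

\medskip
Amenability of finitely presented groups is undecidable by the Adian--Rabin
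theorem. Allowing $\Phi$ to be partial in our construction locates it exactly
in the arithmetical hierarchy.

\begin{cor}\label{cor:pi2}
The set of finite presentations of amenable groups is $\Pi^0_2$-complete, and
in particular is not recursively enumerable. Consequently, for any recursively
axiomatized theory that proves only true statements of arithmetic, there is a
finite presentation of an amenable group whose amenability the theory does not
prove.
\end{cor}

\textbf{Proof}\hspace{5pt} Amenability says that the search in the previous
proof terminates for every $n$. This is a $\Pi^0_2$ statement of arithmetic,
and it is the formalization meant in the last assertion.

Step 1 of Subsection~\ref{subs:group} does not need $\Phi$ to be total. It
produces a finite presentation of $G_\Phi$ effectively from a program for
$\Phi$, because it uses only finitely many facts about $H$ and these do not
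depend on $\Phi$. If $\Phi$ is total then $G_\Phi$ is amenable, by Step 2. If
some $\Phi(k)$ is undefined then all powers of $u_k$ are non-zero, by
Lemma~\ref{lem:nonzero}, so the grading shows that $\bbF_2[u_k]$ is a
polynomial ring. The elements $x_{12}(c)$ and $x_{21}(c)$ with
$c\in\bbF_2[u_k]$ then generate a subgroup of $G_\Phi$ that maps onto
$\mathrm{SL}_2(\bbF_2[u_k])$. The latter contains a non-Abelian free group, by
Nagao's theorem~\cite{Nag}.

Thus $G_\Phi$ is amenable if and only if $\Phi$ is total, and totality is
$\Pi^0_2$-complete~\cite{Rog}. Finally, a theory as in the statement that
proved every true instance of amenability would give a recursive enumeration of
the amenable presentations. \qed

\subsection{Further questions}\label{subs:questions}

Our groups contain all finite symmetric groups, and so are far from solvable.
Kharlampovich, Myasnikov and Sapir~\cite{KMS} used a different simulation of
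machines to construct finitely presented solvable groups with arbitrarily large
computable Dehn functions. No solvable version of Theorem~\ref{thm:folner} is
possible, however: the Magnus embedding and Erschler's estimates for wreath
products~\cite{Ers03} bound the F\o lner function of a solvable group by an
iterated exponential. This does not rule out exponent zero, and Austin's
example~\cite{Aus} is solvable.

\begin{ques}
Is there a finitely presented solvable group whose Hilbert compression exponent
is zero?
\end{ques}

We have only bounded the compression of $G_\Phi$ from above. We have not tried
to prescribe it, as Brieussel and Zheng~\cite{BZ} do for finitely generated
groups.

\begin{ques}
Which numbers in $[0,1]$ are the Hilbert compression exponents of finitely
presented amenable groups?
\end{ques}

Finally, the proof of Lemma~\ref{lem:walsh} uses the orthogonality of the Walsh
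components, and so does not apply as it stands to other target spaces.

\begin{ques}
Does the conclusion of Theorem~\ref{thm:main} hold, for the same groups, with
$\calH$ replaced by an arbitrary uniformly convex Banach space?
\end{ques}

\end{document}
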